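\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\oQ}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\ep}{\epsilon}
\newcommand{\can}{\mathrm{can}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\se}{\mathsf e}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}

\title{Local indecomposability for almost all ordinary modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
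The Coleman--Greenberg conjecture predicts that a $p$-ordinary newform of weight at least $2$ has complex multiplication if its Galois representation splits at $p$. For every odd prime $p$, we prove that it holds for $100\%$ of ordinary newforms, ordered by the maximum of weight and level.

More precisely, the number of counterexamples on $\Gamma_0(N)$, in all weights together, is $O(N\log N\log\log N)$. No hypothesis is made on residual representations or class groups. The proof compares the counterexamples with the $p$-adic valuation of an integer determinant attached to weight one forms, and bounds that integer at the archimedean place.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $f$ be a newform of weight $k\geq2$ that is ordinary at $p$. Its $p$-adic Galois representation $\rho_f$ is reducible on a decomposition group $G_p$ at $p$, and is a direct sum of characters there if $f$ has complex multiplication (CM). Greenberg \cite[Question 1]{GV} and, in another form, Coleman \cite[p.~232]{Col} asked about the converse:
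\begin{equation}
\rho_f|_{G_p}\text{ splits}\quad\Longrightarrow\quad f\text{ has CM}.\tag{CG}
\end{equation}

In weight $2$ one can use Serre--Tate theory, and (CG) is known by work of Serre, Emerton, Ghate, Hida and Zhao \cite{Se,Em,Gh,Hi13,Zh}. In higher weight it is open. Emerton \cite{Em} related it to the $p$-adic variational Hodge conjecture. Castella and Wang-Erickson \cite{CWE1}, and Hida in the appendix to their paper, proved it for minimal forms congruent to a CM form when a certain class group vanishes. Maksoud \cite{Mak} has a related result at Eisenstein primes.

The most general result is that of Ghate and Vatsal \cite{GV}. They show that a Hida family contains only finitely many counterexamples, provided that its residual representation is $p$-distinguished and satisfies the Taylor--Wiles hypothesis. Their proof shows that a certain $p$-adic analytic function is not identically zero. It gives no bound for the number of zeros, and hence no information when the level grows with the weight.

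In this paper we bound the number of counterexamples. The bound is almost linear in the level, covers all weights at once, and holds for every residual representation (Theorem \ref{thm:main}). It follows that (CG) is true for almost all ordinary newforms (Corollary \ref{cor:100}). We do not prove (CG) itself; see \S\ref{ss:question} for the limits of the method.

\subsection{Setup}

Fix an odd prime $p$ and embeddings of $\oQ$ in $\mathbb C$ and $\oQ_p$. Newforms are cuspidal and normalized. Galois conjugate newforms are counted separately, so all primes above $p$ of the Hecke field are taken into account.

Write the level of a newform $f$ as $N_fp^{r(f)}$ with $p\nmid N_f$. Write its character as $\chi_f\ep_f$, with $\chi_f$ defined modulo $N_f$ and $\ep_f$ modulo $p^{r(f)}$. Suppose that $f$ has weight at least $2$. We call it \emph{ordinary} if $a_p(f)$ is a $p$-adic unit, and \emph{split} if in addition $\rho_f|_{G_p}$ is a sum of two characters. We call it \emph{exceptional} if it is split and does not have CM. Thus (CG) says that there are no exceptional newforms.

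Let $\psi(N)=N\prod_{\ell\mid N}(1+1/\ell)$. Let $\nu(N)$ be the number of primes dividing $N$, and let $s(N)^2$ be the largest square dividing $N$.

\subsection{Results, Part I}

\begin{thm}\label{thm:main}
There is a constant $c$, depending only on $p$, such that for every $N$ prime to $p$,
\[
\sum_f p^{-r(f)}\ \leq\ c\,\psi(N)\log(2N),
\]
where $f$ runs over the exceptional newforms of all weights with $N_f=N$ and $\chi_f=1$.

In particular, at most $c\,\psi(N)\log(2N)$ newforms on $\Gamma_0(N)$, in all weights together, fail to satisfy \textup{(CG)}.
\end{thm}

For comparison, the number of ordinary forms on $\Gamma_0(N)$ in a \emph{single} weight $k>2$ with $k\equiv2\pmod{p-1}$ has order of magnitude $\psi(N)$. There is also a version for arbitrary characters.

\begin{thm}\label{thm:main1}
There is a constant $c$, depending only on $p$, such that for every $N$ prime to $p$,
\[
\sum_f p^{-r(f)}\ \leq\ c\,2^{\nu(N)}s(N)\,N\psi(N)\log(2N),
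\]
where $f$ runs over all exceptional newforms with $N_f=N$.
\end{thm}

\begin{rem}
The proof also shows that these sums have finitely many terms. This recovers the theorem of \cite{GV} without its residual hypotheses.
\end{rem}

\subsection{Results, Part II}

We now let the level vary. Implied constants depend only on $p$, and on $\delta>0$ where it appears.

\begin{thm}\label{thm:density}
Let $W\geq p+1$, and let $T$ be sufficiently large in terms of $p$.
\begin{enumerate}
\item The number of exceptional newforms of level at most $T$, of any weight, is $O(T^{3+\delta})$. The number with trivial character is $O(T^2\log T)$.
\item Among the ordinary newforms of weight at most $W$ and level at most $T$, the proportion of exceptional ones is $O(T^\delta/W)$. Among those with trivial character it is $O(\log T/W)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:100}
For every odd prime $p$, \textup{(CG)} holds for $100\%$ of the $p$-ordinary newforms, ordered by the maximum of weight and level. The same is true among those with trivial character.
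\end{cor}

For trivial character, the proportion of exceptions tends to $0$ even when the level is allowed to be as large as $e^{o(W)}$.

\subsection{Method of weight one determinants}

A split form of weight $k$ has an ordinary companion of weight $2-k$ \cite{BE}. The relation between the two is linear in their $q$-expansions. It therefore defines a matrix $\Phi$ over the Iwasawa algebra, whose kernel at a given weight detects the split forms of that weight.

Ghate and Vatsal had the idea of specializing this relation to weight one. There, the gluing theorem of Buzzard and Taylor \cite{BT,Buz} shows that its solutions are classical. We use the same specialization, but we study the \emph{non-zero elementary divisors} of the specialized matrix as well as its kernel. There are three steps.

\begin{enumerate}
\item An approximate solution in weight one is approximately classical, with constants independent of the tame level (\S\ref{sec:gluing}). The constants are uniform because every estimate is made on one fixed modular curve.
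\item Classicality in weight one is expressed by an integer matrix whose entries are polynomially bounded in the level. Hadamard's inequality then bounds the elementary divisors of $\Phi$ in weight one (\S\ref{sec:divisors}).
\item An integral power series with small valuation at one point has few zeros. We apply this to a minor of $\Phi$, after adding equations that account for the dihedral weight one forms (\S\ref{sec:proofs}).
\end{enumerate}

The matrix $\Phi$ is an elementary relative of the bi-ordinary complex of Castella and Wang-Erickson \cite{CWE2}, who also relate the weight one fiber of their complex to integral coherent cohomology. The role of weight one forms modulo $p^n$ in deformation theory was shown by Calegari and Geraghty \cite{CaGe}. The Gauss sum identity in \S\ref{ss:glue} is a variant of the one in \cite{Buz}. Describing weight one forms as quotients of forms of higher weight is a familiar computational device \cite{Sch}. What is new here is the uniform estimate of step (1), and the use of archimedean sizes to count split forms.

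\subsection{A question}\label{ss:question}

In a single weight, the bound of Theorem \ref{thm:main} is larger than the number of forms. So it says nothing when the weight is fixed and $N\to\infty$. The main loss occurs where the $p$-part of an integer is bounded by the whole integer. Can the bound be improved to $o(\psi(N))$?

\subsection{Notation and conventions}

We normalize $v(p)=1$ and $|x|=p^{-v(x)}$. For a $q$-series $F=\sum a_n(F)q^n$, put $\|F\|=\sup_n|a_n(F)|$ and $F^{[p]}=\sum_{p\nmid n}a_n(F)q^n$. Pairs carry the maximum norm. Fix a primitive $p^3$-th root of unity $\zeta$, and put $\cO=\Z_p[\zeta]$ and $L=\cO[1/p]$.

The letters $c>0$ and $\theta\in(0,1)$ denote constants that \emph{depend only on $p$}. They may change from line to line.

Until \S\ref{ss:final}, we fix integers $M,N$ with
\[
p\nmid N,\qquad 8\mid M,\qquad M^2\mid N,
\]
and put
\[
\Gamma=\Gamma_0(N)\cap\Gamma_1(M),\qquad
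\Gamma'=\Gamma\cap\Gamma_1(p^3)\cap\Gamma_0(p^6),\qquad
\mu=[\SL_2(\Z):\Gamma].
\]
Thus $\mu=\psi(N)\varphi(M)$. We write $S_k(\Gamma',R)$ for the cusp forms whose $q$-expansion at $\infty$ has coefficients in $R$.

\section{Hida families and companion forms}

In this section we construct the matrix $\Phi$ and describe the classical weight one forms that will occur.

\subsection{Hida theory}

A \emph{weight} is a character $\kappa(x)=x^{k-1}\ep(x)$ of $\Z_p^\times$, where $k\in\Z$ and $\ep$ has finite order. Put $\cO_\kappa=\cO[\ep]$. Let $S(\kappa)\subset\cO_\kappa[\![q]\!]$ be the module of ordinary $p$-adic cusp forms of tame level $\Gamma$, weight $k$ and character $\ep$ at $p$. The operator $U_p$ is an automorphism of $S(\kappa)$.

Let $\Lambda=\cO[\![\Z_p^\times]\!]$, with group elements $[x]$. Let $\cS\subset\Lambda[\![q]\!]$ consist of the series whose specialization at each $\kappa$ with $k\geq2$ lies in $S(\kappa)$. We use the following facts from Hida theory; see \cite{Hi86}, \cite[Thm.~1.1]{Hi02} and \cite[\S6]{Pi}.
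\begin{itemize}
\item The $\Lambda$-module $\cS$ is finitely generated and projective, of rank at most $c\mu$ on each of the $p-1$ components of $\Lambda$. It is stable under the Hecke operators.
\item For every weight $\kappa$, specialization gives $\cS\otimes_{\Lambda,\kappa}\cO_\kappa\cong S(\kappa)$.
\item The elements of $S(\kappa)$ are overconvergent. They are classical if $k\geq2$.
\end{itemize}

Let $\chi$ be a quadratic character whose conductor $D$ satisfies $D^2\mid N$, and put $R_\chi F=\sum\chi(n)a_n(F)q^n$. Since $DM\mid N$, this twist preserves the level \cite[Prop.~3.64]{Sh}. We have $U_pR_\chi=\chi(p)R_\chi U_p$, so $R_\chi$ acts on $\cS$ and on each $S(\kappa)$. Also $T_\ell R_\chi=\chi(\ell)R_\chi T_\ell$ for $\ell\nmid Np$.

\subsection{The companion map}

Let $\cS^\iota\subset\Lambda[\![q]\!]$ be the image of $\cS$ under the involution $[x]\mapsto[x]^{-1}$, applied to coefficients. Define a $\Lambda$-linear map
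\[
\Phi:\cS\oplus\cS^\iota\longrightarrow\Lambda[\![q]\!],\qquad
\Phi(F,G)=\sum_{p\nmid n}\bigl(a_n(F)-[n]\,a_n(G)\bigr)q^n.
\]
Its specialization at $\kappa$ is a map $\Phi_\kappa:S(\kappa)\oplus S(\kappa^{-1})\to\cO_\kappa[\![q]\!]$. When discussing eigenforms, we tacitly extend scalars to $\oQ_p$.

Let $f$ be an ordinary newform of weight $k\geq2$ such that $N_f\mid N$ and the conductor of $\chi_f$ divides $M$. Put $\kappa_f(x)=x^{k-1}\ep_f(x)$, and let $f^\circ\in S(\kappa_f)$ be the ordinary $p$-stabilization of $f$. If $r(f)>0$, then $f^\circ=f$.

\begin{prop}[Breuil--Emerton]\label{prop:BE}
If $f$ is split, there is $g\in S(\kappa_f^{-1})$ with $\Phi_{\kappa_f}(f^\circ,g)=0$. Moreover, $\ep_f$ has conductor $p^{r(f)}$.
\end{prop}

\begin{proof}
If the conductor of $\ep_f$ is smaller than $p^{r(f)}$, then ordinarity forces $k=2$ and $r(f)=1$ \cite[Thm.~4.6.17]{Mi}. In that case $\rho_f|_{G_p}$ is semistable but not crystalline, so it does not split.

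If $r(f)=0$, let $\tilde f$ be the non-ordinary $p$-stabilization of $f$. Otherwise let $\tilde f$ be the newform attached to $f\otimes\ep_f^{-1}$. In both cases $\tilde f$ has slope $k-1$, and $a_n(\tilde f)=\ep_f(n)^{-1}a_n(f)$ for $p\nmid n$. By \cite[Thms.~4.3.3 and 4.4.8]{BE}, $\rho_f|_{G_p}$ splits if and only if $\tilde f=(q\,d/dq)^{k-1}g$ for an overconvergent form $g$ of weight $2-k$.

After subtracting a constant when $k=2$, the form $g$ is an eigenform of slope $0$ and character $\chi_f\ep_f^{-1}$. It is a $p$-adic cusp form because its Galois representation is irreducible. Finally, $a_n(f)=\kappa_f(n)a_n(g)$ for $p\nmid n$.
\end{proof}

\subsection{Classical forms of weight one}

From now on, $\ep$ denotes a character of conductor exactly $p^3$, viewed as a weight with $k=1$. It takes values in $\cO$. Put $S^{\cl}=S(\ep)\cap S_1(\Gamma',L)$.

\begin{lem}\label{lem:wt1}
The space $S^{\cl}\otimes\oQ_p$ has as a basis the forms $h(q^d)$, where $h$ runs over the weight one newforms with $r(h)=3$, $\ep_h=\ep$ and $\chi_h$ of conductor dividing $M$, and where $dN_h\mid N$. Moreover:
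\begin{enumerate}
\item For every $F\in S^{\cl}\otimes L$ there is $G\in S(\ep^{-1})\otimes L$ with $\Phi_\ep(F,G)=0$.
\item Each $\rho_h$ is induced from a quadratic field in which $p$ splits.
\item If a prime $\ell$ divides $N$ exactly once, then $\ell\nmid N_h$.
\end{enumerate}
\end{lem}

\begin{proof}
A weight one newform with $\ep_h=\ep$ has $a_p(h)\neq0$ exactly when $r(h)=3$ \cite[Thm.~4.6.17]{Mi}. In that case, by \cite{DS}, $a_p(h)$ is a root of unity and $\rho_h$ restricts to $\ep\oplus1$ on inertia at $p$. This gives the basis.

The newform $h'$ attached to $h\otimes\ep^{-1}$ is then ordinary of level $N_hp^3$. For (1), take $G=\ep(d)^{-1}h'(q^d)$ when $F=h(q^d)$, and descend to $L$ by linear algebra.

The projective image of $G_p$ under $\rho_h$ is cyclic of order at least $p^2\geq9$. So the projective image of $\rho_h$ is not $A_4$, $S_4$ or $A_5$. It is therefore dihedral, and $G_p$ maps into its cyclic subgroup of index $2$. This proves (2).

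In (3) we have $\ell\nmid M$. If $\ell\mid N_h$, then $\ell a_\ell(h)^2$ is a root of unity \cite[Thm.~4.6.17]{Mi}. This is impossible, as $a_\ell(h)$ is an algebraic integer.
\end{proof}

\section{Gluing, uniformly in the level}\label{sec:gluing}

In this section we show that if $\Phi_\ep(F,G)$ is small, then certain multiples of $F$ are close to classical forms.

\subsection{Modular curves}

A $\Gamma$-structure on an elliptic curve $E$ is a cyclic subgroup of order $N$, together with an embedding of $\boldsymbol\mu_M$ in it. Let $\fM/\cO$ be the smooth compactified curve classifying these, and let $\omega$ be its Hodge bundle.

Let $X/L$ be the compactified curve that classifies in addition a point $P$ of order $p^3$. Let $Y/L$ classify instead a basis $(P,Q)$ of $E[p^3]$ with Weil pairing $\zeta$. We write $\fM^0,X^0,Y^0$ for the same curves with $\Gamma_1(8)$ in place of $\Gamma$. \emph{These three curves depend only on $p$.} The map $\fM\to\fM^0$ is finite and flat, and \'etale away from the cusps. The bundle $\omega$ is pulled back from $\fM^0$.

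We use Berkovich spaces over $\mathbb C_p$, and affinoid domains are strictly affinoid. A subset of $X^0$ or $Y^0$ and its inverse image in $X$ or $Y$ are denoted by the same letter. The integral structure over $\fM^0$ gives a norm on $\omega$, and $\|\cdot\|_D$ denotes the supremum over $D$.

There are maps
\[
\lambda:Y\to X,\ (E,P,Q)\mapsto(E/\langle Q\rangle,P),\qquad
\tau_a:Y\to Y,\ (E,P,Q)\mapsto(E,P,Q+aP),
\]
for $a\in\Z/p^3\Z$. We take $q$-expansions at $(\mathrm{Tate}(q),\zeta)$ on $X$, and at $(\mathrm{Tate}(q^{p^3}),\zeta,q)$ on $Y$. The cusp forms of weight $k$ on $Y$ are then identified with $S_k(\Gamma',L)$, and $\tau_a^*$ acts by $q\mapsto\zeta^aq$. Pulling back by $\lambda$ and the isogeny $E\to E/\langle Q\rangle$ preserves $q$-expansions and does not increase norms. We use the same letter for a form on $X$ and its pullback.

The ordinary locus of $Y$, in which we include the points of bad reduction, is a disjoint union of affinoids indexed by $\mathbb P^1(\Z/p^3\Z)$. Let $Z_\infty$ be the one where $\langle P\rangle$ is multiplicative, and $Z_a$ the one where $\langle Q+aP\rangle$ is multiplicative. Let $Y^{\mathrm{ss}}$ be the supersingular locus, and put
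\[
\Omega=Y^{\mathrm{ss}}\cup Z_\infty .
\]
The Katz--Mazur model of $Y^0$ has reduced special fiber. This fiber is a union of Igusa curves, one for each ordinary component, and each of them passes through every supersingular point \cite[Thm.~13.7.6]{KM}. Formal fibers are connected \cite{Bos}. Hence $\Omega$ and $Y^0\smallsetminus Z_0$ are connected open subsets of $Y^0$.

For $(E,P)\in X$, put $H_i=\langle P\rangle[p^i]$. For $i=1,2,3$, let $d_i\in[0,1]$ be the degree of $H_i/H_{i-1}$. That is, $d_i$ is the valuation of the map on integral invariant differentials induced by $E/H_{i-1}\to E/H_i$. Put
\[
X^{\can}=\{d_1=d_2=d_3=1\},\qquad X^+=\{d_1>0\},\qquad X[\delta]=\{d_1\geq\delta\}.
\]
The function $d_1\circ\lambda$ equals $0$ on $Z_0$ and $1$ on the other ordinary components, and it lies in $(0,1)$ on $Y^{\mathrm{ss}}$. Thus $\lambda^{-1}(X^+)=Y\smallsetminus Z_0$, and $X^+$ is connected and open in $X^0$.

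Let $x$ be the modular function $p^6\Delta(q^p)/\Delta(q)$ on $X^0$. At points of good reduction $v(x)=12d_1-6$. Together with the $q$-expansions at the cusps, this gives $X[\delta]=\{v(x)\geq12\delta-6\}$ for rational $\delta\in(0,1)$. So $X[\delta]$ is affinoid.

Finally, Igusa curves are irreducible. The $q$-expansion principle therefore gives $\|F\|=\|F\|_{X^{\can}}$ for sections over $X^{\can}$, and $\|F\|=\|F\|_{Z_\infty}$ for sections over $Z_\infty$.

\subsection{Propagation of smallness}

The following is a non-archimedean form of the two-constants theorem.

\begin{lem}\label{lem:two}
Let $\mathcal U$ be a connected open subset of $X^0$ or $Y^0$ that omits a cusp. Let $D_1,D_2\subset\mathcal U$ be non-empty affinoid domains. There are a compact $D_3\subset\mathcal U$ and constants $c>0$ and $0<\theta<1$, all independent of $\Gamma$, such that
\[
\|F\|_{D_2}\leq c\,\|F\|_{D_1}^{\theta}\,\|F\|_{D_3}^{1-\theta}
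\]
for every section $F$ of $\omega$ over the inverse image of $\mathcal U$.
\end{lem}

\begin{proof}
Choose an affinoid $D_3\subset\mathcal U$ such that $D_1\cup D_2$ lies in one connected component of its interior. Choose a skeleton $\Sigma$ of $D_3$ whose vertices include the Shilov boundaries of $D_1$, $D_2$ and $D_3$.

First let $\phi\neq0$ be a function on $\mathcal U$ itself, and put $u=\log\|\phi\|_{D_3}-\log|\phi|$. Then $u\geq0$ on $D_3$. At interior points of $\Sigma$, the outgoing slopes of $u$ sum to zero \cite[Thm.~5.15]{BPR}. The slopes into the discs of $D_3\smallsetminus\Sigma$ are non-negative. So $u$ is concave on each edge of $\Sigma$, and at each vertex $y$ interior to $D_3$ we have
\[
\sum_e\frac{u(y_e)-u(y)}{\mathrm{length}(e)}\leq0.
\]
Here $e$ runs over the edges leaving $y$, and $y_e$ is the other end of $e$. Since $u\geq0$, it follows that $u(y)\geq\theta_0u(y_e)$ for some $\theta_0\in(0,1)$ depending only on $\Sigma$.

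Each Shilov point of $D_2$ is joined to a Shilov point of $D_1$ by a path through interior vertices. Hence $\min_{D_2}u\geq\theta\min_{D_1}u$, where $\theta$ is a fixed power of $\theta_0$. This is the desired inequality for $\phi$, with $c=1$.

Next let $\phi$ be a function on the inverse image of $\mathcal U$. Let $t^n+b_1t^{n-1}+\dots+b_n$ be its characteristic polynomial over $\mathcal U$. Then $\|\phi\|_D=\max_i\|b_i\|_D^{1/i}$ for every compact $D\subset\mathcal U$. So the same inequality holds for $\phi$.

By the Manin--Drinfeld theorem, some power $\omega^m$ on the base curve has a section $\sigma$ that vanishes only at the omitted cusp. Apply the inequality to $\phi=F^m/\sigma$.
\end{proof}

\subsection{Analytic continuation}

\begin{prop}\label{prop:cont}
Every $F\in S(\ep^{\pm1})$ extends to a cuspidal section of $\omega$ over $X^+$. For each compact $D\subset X^+\subset X^0$ there is $c_D$, independent of $\Gamma$ and $F$, with $\|F\|_D\leq c_D\|F\|$.
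\end{prop}

\begin{proof}
The extension is that of \cite{Buz}. We recall its construction in order to track norms. The correspondence $U_p$ sends $y=(E,P)$ to the points $y'=(E/C,P)$, where $C\neq H_1$ has order $p$. We have $|U_pF(y)|\leq p\max_{y'}|F(y')|$.

The $p+1$ subgroups of order $p$ of $E$ have degrees $1-b,b/p,\dots,b/p$ for some $b\in[0,p/(p+1)]$ \cite[Thm.~3.10.7]{Ka}. Since $d_1(y')=1-\deg C$, we obtain
\[
d_1(y')\geq\min\Bigl(p\,d_1(y),\ 1-\frac{1-d_1(y)}p\Bigr),\qquad
d_2(y')=d_1(y),\qquad d_3(y')=d_2(y).
\]
So for $\delta,\eta\in(0,1)$, the correspondence $U_p^n$ carries $X[\delta]$ into $\{\min_id_i\geq1-\eta\}$ once $n$ is large in terms of $p,\delta,\eta$. The latter sets form a fundamental system of neighborhoods of $X^{\can}$.

The finitely generated module $S(\ep^{\pm1})$ consists of forms that converge on one of these neighborhoods. The formula $F=U_p^n(U_p^{-n}F)$ therefore extends $F$ to $X^+$, compatibly with $U_p$. The extension vanishes at the cusps.

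Let $m(\delta)<\infty$ be the supremum of $\|F\|_{X[\delta]}$ over $F\in S(\ep^{\pm1})$. Since $U_p$ is an automorphism of this $\cO$-module,
\[
m(\delta)\leq p^{n(\delta)}m(1/2),
\]
with $n(\delta)$ independent of $\Gamma$. Now apply Lemma \ref{lem:two} with $\mathcal U=X^+$, $D_1=X^{\can}$ and $D_2=X[1/2]$. It gives $m(1/2)\leq c\,m(\delta_0)^{1-\theta}$ for some $\delta_0$ depending only on $p$. The two inequalities imply $m(1/2)\leq c$, and the proposition follows.
\end{proof}

Thus the elements of $S(\ep^{\pm1})$ are sections over $Y\smallsetminus Z_0$, uniformly bounded on compact sets. The next lemma uses the fact that $\ep$ is primitive.

\begin{lem}\label{lem:deplete}
We have $\|G\|\leq c\,\|G^{[p]}\|$ for all $G\in S(\ep^{-1})\otimes L$.
\end{lem}

\begin{proof}
We may assume $\|G\|=1$. Fix a non-empty affinoid domain $D\subset Y^{\mathrm{ss}}\subset Y^0$ that is stable under $\SL_2(\Z/p^3\Z)$. Put $\tau=\tau_{p^2}$. The $q$-expansion shows that $\|\tau^*G-G\|\leq\|G^{[p]}\|$. Lemma \ref{lem:two} for $\Omega$ and Proposition \ref{prop:cont} then give
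\[
\|\tau^*G-G\|_D\leq\eta,\qquad\text{where }\eta=c\,\|G^{[p]}\|^\theta .
\]

The form $G$ is invariant under $\sigma:(P,Q)\mapsto(P+Q,Q)$. By the ultrametric inequality, $\|g^*G-G\|_D\leq\eta$ for all $g$ in the group generated by $\sigma$ and $\tau$. The elements $\sigma^i\tau\sigma^{-i}$ for $i=0,1,2$ generate the kernel $\mathfrak{sl}_2(\mathbb F_p)$ of reduction modulo $p^2$, because $p$ is odd. So we may take for $g$ the map $(P,Q)\mapsto(bP,b^{-1}Q)$ with $b=1+p^2$. It multiplies $G$ by a primitive $p$-th root of unity. Hence $\|G\|_D\leq p\eta$.

A second application of Lemma \ref{lem:two}, from $D$ to $Z_\infty$, gives $1=\|G\|_{Z_\infty}\leq c\,\|G\|_D^\theta$. Therefore $\|G^{[p]}\|$ is bounded below by a positive constant.
\end{proof}

\subsection{A Cousin problem with bounds}

Cover $Y$ by the affinoids
\[
A=\{|x\circ\lambda|\leq1\},\qquad B=\{|x\circ\lambda|\geq1\}.
\]
Then $Z_\infty\subset A\subset Y\smallsetminus Z_0$, while $B\subset Y^{\mathrm{ss}}\cup Z_0$. In particular, $A\cap B\subset Y^{\mathrm{ss}}$.

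\begin{lem}\label{lem:cousin}
There is an integer $w>1$ with $w\equiv1\pmod{12}$, depending only on $p$, with the following property. Every section $\phi$ of $\omega^w$ on $A\cap B$, defined over $L$, can be written as $\phi_A-\phi_B$. Here $\phi_A$ and $\phi_B$ are cuspidal sections on $A$ and $B$, defined over $L$, and $\|\phi_A\|_A\leq c\,\|\phi\|_{A\cap B}$.
\end{lem}

\begin{proof}
Let $\fY^0$ be the normalization of $\fM^0\times\mathbb P^1_{\cO}$ in $Y^0$, where the map to $\mathbb P^1$ is $x\circ\lambda$. Let $\mathcal R^0$ and $\mathcal R^1$ be the direct image and the first higher direct image of $\cO_{\fY^0}$ on $\fM^0$. The sheaf $\mathcal R^1$ is killed by some power $p^a$. Since $\omega$ is ample, $\mathcal R^0$ is a quotient of a sum of copies of $\omega^{-b}$ for some $b\geq0$. Choose $w\geq b+14$ with $w\equiv1\pmod{12}$.

Put $\fY'=\fY^0\times_{\fM^0}\fM$. By flat base change, the direct images of $\cO_{\fY'}$ on $\fM$ are the pullbacks of $\mathcal R^0$ and $\mathcal R^1$. The Kodaira--Spencer isomorphism shows that $H^1(\fM,\omega^j)=0$ for $j\geq2$, and $H^2$ vanishes on $\fM$. Hence $H^1(\fM,\mathcal R^0\otimes\omega^{w-12})=0$. By the Leray spectral sequence, $p^a$ kills $H^1(\fY',\omega^{w-12})$.

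Let $n:\fY\to\fY'$ be the normalization, which is a model of $Y$. Let $\mathcal I$ be the ideal sheaf of the closure of its cusps. Multiplication by $\Delta$ defines a map
\[
\omega^{w-12}\longrightarrow n_*(\mathcal I\omega^w)
\]
on $\fY'$. It is an isomorphism where $\Delta\neq0$, because there $\fY'$ is \'etale over $\fY^0$ and hence normal. The locus $\Delta=0$ is finite over $\cO$, because $x\circ\lambda$ specializes to $0$ or $\infty$ at points of bad reduction. So the map is surjective on $H^1$, and $p^a$ kills $H^1(\fY,\mathcal I\omega^w)$.

The sets $A$ and $B$ are the generic fibers of two open formal subschemes covering the $p$-adic completion of $\fY$. Since $\fY$ is normal, sections of norm at most $1$ are formal sections \cite[Thm.~7.4.1]{dJ}. The lemma now follows from formal GAGA and the Mayer--Vietoris sequence.
\end{proof}

\subsection{Approximate gluing}\label{ss:glue}

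Fix $w$ as in Lemma \ref{lem:cousin}. Put $\se_1=E_4^{(w-1)/4}$ and $\se_2=E_6^{(w-1)/6}$, where $E_4,E_6\in1+q\Z[\![q]\!]$ are the Eisenstein series of level one. These two forms have weight $w-1$, and they have no common zero in characteristic zero.

\begin{prop}\label{prop:glue}
Let $F\in S(\ep)$ and $G\in S(\ep^{-1})$. There are $h_1,h_2\in S_w(\Gamma',L)$ such that
\[
\|h_i-\se_iF\|\leq c\,\|\Phi_\ep(F,G)\|^\theta\qquad(i=1,2).
\]
\end{prop}

\begin{proof}
Let $\mathfrak g=\sum_a\ep(a)^{-1}\zeta^a$, where $a$ runs over $(\Z/p^3\Z)^\times$. Put
\[
F'=\frac1{p-1}\Bigl(\ \sum_{b=1}^{p-1}\tau_{bp^2}^*F+\frac p{\mathfrak g}\sum_a\ep(a)^{-1}\tau_a^*G\Bigr).
\]
The pullback of $F$ or $G$ by $\tau_a$ is defined away from $Z_a$, and only non-zero indices occur in the formula. So $F'$ is a cuspidal section on $\Omega\cup Z_0$, which contains $B$.

The sum $\sum_{b=1}^{p-1}\zeta^{bp^2n}$ equals $p-1$ if $p\mid n$, and $-1$ otherwise. Since $\ep$ is primitive, the sum $\sum_a\ep(a)^{-1}\zeta^{an}$ equals $0$ if $p\mid n$, and $\ep(n)\mathfrak g$ otherwise. Hence, on $q$-expansions,
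\[
F-F'=\frac p{p-1}\,\Phi_\ep(F,G).
\]
Both $F$ and $F'$ are uniformly bounded on compact subsets of $\Omega$. Lemma \ref{lem:two}, from $Z_\infty$ to $A\cap B$, gives $\|F-F'\|_{A\cap B}\leq c\,\|\Phi_\ep(F,G)\|^\theta$.

Apply Lemma \ref{lem:cousin} to $\phi=\se_i(F-F')$. The sections $\se_iF-\phi_A$ on $A$ and $\se_iF'-\phi_B$ on $B$ glue to a cusp form $h_i$ on $Y$. Since $Z_\infty\subset A$, we have $\|h_i-\se_iF\|\leq\|\phi_A\|_A$.
\end{proof}

\section{Elementary divisors in weight one}\label{sec:divisors}

In this section we prove the main estimate, Theorem \ref{thm:tor}.

\subsection{Minors}

Let $\alpha$ be an $\cO$-linear map from a finite free module $V$ to a product of copies of $\cO$, such as $\cO[\![q]\!]$. Let $\varrho$ be its rank. There is a basis $(v_i)$ of $V$ such that the $v_i$ with $i>\varrho$ span $\ker\alpha$, and
\[
\Bigl\|\alpha\Bigl(\sum_i x_iv_i\Bigr)\Bigr\|=\max_{i\leq\varrho}\,p^{-e_i}|x_i|.
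\]
We call $e_1,\dots,e_\varrho\geq0$ the \emph{exponents} of $\alpha$, and put $t(\alpha)=\sum e_i$. Equivalently, $t(\alpha)$ is the least valuation of a $\varrho\times\varrho$ minor of $\alpha$.

If $\alpha'$ is a second such map on $V$, then a block triangular minor shows that the combined map satisfies
\begin{equation}\label{eq:block}
t\bigl((\alpha,\alpha')\bigr)\leq t(\alpha)+t(\alpha'|_{\ker\alpha}).
\end{equation}
If $p^aV\subset V'\subset V$, then
\begin{equation}\label{eq:index}
t(\alpha|_{V'})\leq t(\alpha)+a\rank V.
\end{equation}

\subsection{An archimedean bound}

Define
\[
\beta:S_w(\Gamma',\cO)^2\longrightarrow\cO[\![q]\!],\qquad
\beta(h_1,h_2)=\se_2h_1-\se_1h_2 .
\]
Since $\se_1$ and $\se_2$ have no common zero, $\ker\beta$ consists of the pairs $(\se_1h,\se_2h)$ with $h\in S_1(\Gamma',\cO)$.

\begin{prop}\label{prop:arch}
We have $t(\beta)\leq c\mu\log\mu$.
\end{prop}

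\begin{proof}
By the valence formula, there is $J\leq c\mu$ such that a cusp form of weight at most $2w$ on $\Gamma'$ is determined by its first $J$ coefficients.

The space $S_w(\Gamma',\mathbb C)$ has a basis of forms $f(q^d)$ with $f$ a newform. For each of these and each $j\leq J$, consider
\[
h_{f,d,j}=\sum_{f'}a_j(f')\,f'(q^d)\ \in\ S_w(\Gamma',\Z),
\]
where $f'$ runs over the Galois conjugates of $f$. The vectors $(a_j(f'))_{j\leq J}$ are linearly independent, so the $h_{f,d,j}$ span $S_w(\Gamma',\mathbb C)$. There are at most $c\mu$ conjugates, and $|a_n(f')|_\infty\leq n^w$ by Deligne's bound. So the first $J$ coefficients of $h_{f,d,j}$ are integers of absolute value at most $\mu^c$. The same is true of $\se_ih_{f,d,j}$, since the coefficients of $\se_i$ grow polynomially.

Let $\varrho\leq c\mu$ be the rank of $\beta$. Among the vectors $(h_{f,d,j},0)$ and $(0,h_{f,d,j})$, choose $\varrho$ with independent images under $\beta$. These images have weight $2w-1$. So the matrix of their first $J$ coefficients has a non-zero $\varrho\times\varrho$ minor $m\in\Z$. This minor is an $\cO$-linear combination of minors of $\beta$, so $t(\beta)\leq v(m)$. By Hadamard's inequality,
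\[
p^{v(m)}\leq|m|_\infty\leq(\sqrt\varrho\,\mu^c)^\varrho.\qedhere
\]
\end{proof}

\subsection{The bound for the companion map}

Put $V=S(\ep)\oplus S(\ep^{-1})$. It is the unit ball of $V\otimes L$, and its rank is at most $c\mu$.

\begin{lem}\label{lem:kernel}
\begin{enumerate}
\item Projection to the first factor embeds $\ker\Phi_\ep$ in $S^{\cl}$. The image contains $p^aS^{\cl}$ for an integer $a$ depending only on $p$.
\item Let $(F,G)\in V$ and $h\in S_1(\Gamma',L)$. Suppose that $\|\Phi_\ep(F,G)\|\leq\eta$ and $\|F-h\|\leq\eta$. Then $(F,G)$ lies within distance $c\eta$ of $\ker\Phi_\ep\otimes L$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\Phi_\ep(F,G)=0$, then $\se_1F$ and $\se_2F$ are classical by Proposition \ref{prop:glue}. Hence $F\in S^{\cl}$. Also $\|G\|\leq c\|F\|$ by Lemma \ref{lem:deplete}. Together with Lemma \ref{lem:wt1}(1), this proves (1).

For (2), the diamond operators at $p$ preserve $Z_\infty$, so they are isometries. The projector onto the character $\ep$ therefore has norm at most $p^2$. The ordinary projector has norm at most $1$. Both fix $F$. Applying them to $h$ gives $F_0\in S^{\cl}\otimes L$ with $\|F-F_0\|\leq p^2\eta$.

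Choose $G_0$ with $\Phi_\ep(F_0,G_0)=0$, by Lemma \ref{lem:wt1}(1). Then $\|(G-G_0)^{[p]}\|\leq p^2\eta$, and Lemma \ref{lem:deplete} gives $\|G-G_0\|\leq c\eta$.
\end{proof}

\begin{thm}\label{thm:tor}
We have $t(\Phi_\ep)\leq c\mu\log\mu$.
\end{thm}

\begin{proof}
Fix $\theta$ as in Proposition \ref{prop:glue}. Let $n(s)$ and $n'(s)$ be the numbers of exponents $\geq s$ of $\Phi_\ep$ and of $\beta$, respectively. We claim that there is $s_0$, depending only on $p$, such that
\[
n(s)\leq n'(\theta s/2)\qquad\text{for all }s\geq s_0 .
\]
Granting this, we have
\[
t(\Phi_\ep)=\int_0^\infty n(s)\,ds\leq s_0\rank V+\frac2\theta\,t(\beta),
\]
and Proposition \ref{prop:arch} finishes the proof.

To prove the claim, choose bases adapted to the exponents of $\Phi_\ep$ and $\beta$. Let $(F_i,G_i)$, for $1\leq i\leq n(s)$, be the basis vectors of $V$ with exponent at least $s$. Proposition \ref{prop:glue} gives $\mathbf h_i\in S_w(\Gamma',L)^2$ with
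\[
\|\mathbf h_i-(\se_1F_i,\se_2F_i)\|\leq cp^{-\theta s}.
\]
Suppose that $n(s)>n'(\theta s/2)$. Then there are $x_i\in\cO$, at least one of them a unit, such that $\mathbf h=\sum x_i\mathbf h_i$ has coordinate zero on every basis vector for $\beta$ of exponent at least $\theta s/2$. Put $(F,G)=\sum x_i(F_i,G_i)$.

Since $\se_2(\se_1F)=\se_1(\se_2F)$, we have $\|\beta(\mathbf h)\|\leq cp^{-\theta s}$. So the coordinates of $\mathbf h$ on the basis vectors of exponent less than $\theta s/2$ have absolute value at most $cp^{-\theta s/2}$. The remaining basis vectors span $\ker\beta$. Thus $\mathbf h$ is within $cp^{-\theta s/2}$ of a pair $(\se_1h,\se_2h)$ with $h\in S_1(\Gamma',L)$. As $\se_1$ is a unit of $\cO[\![q]\!]$, we obtain $\|F-h\|\leq cp^{-\theta s/2}$.

We also have $\|\Phi_\ep(F,G)\|\leq p^{-s}$. By Lemma \ref{lem:kernel}(2), $(F,G)$ is within $cp^{-\theta s/2}$ of $\ker\Phi_\ep\otimes L$. But some $x_i$ is a unit, so this distance equals $1$. This is a contradiction once $s$ is large in terms of $p$.
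\end{proof}

\section{Counting split forms}\label{sec:proofs}

In this section we deduce the results of the introduction. Let $\cE(N,M)$ be the set of exceptional newforms $f$ such that
\begin{itemize}
\item $N_f$ divides $N$, and the conductor of $\chi_f$ divides $M$;
\item every prime that divides $N$ exactly once divides $N_f$.
\end{itemize}
Let $\cE_\kappa$ be the subset on which $\kappa_f=\kappa$.

Each component of $\Lambda$ has the form $\cO[\![\gamma-1]\!]$, where $\gamma=[1+p]$, and carries a character $\ep$ of conductor $p^3$. We fix a component and such an $\ep$, and restrict all modules and maps to that component.

\subsection{Accounting for dihedral forms}

The kernel of $\Phi_\ep$ may be larger than the generic kernel of $\Phi$, because of forms induced from real quadratic fields. We correct this by adding equations.

\begin{prop}\label{prop:Psi}
There is a $\Lambda$-linear endomorphism $\Theta$ of $\cS$ such that the map $\Psi(F,G)=(\Phi(F,G),\Theta F)$ has the following properties.
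\begin{enumerate}
\item $t(\Psi_\ep)\leq c\mu\log\mu$.
\item For every weight $\kappa$ on the component with $k\geq2$,
\[
\rank\ker\Psi_\kappa-\rank\ker\Psi_\ep\ \geq\ \tfrac12\,\#\cE_\kappa .
\]
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:block}, \eqref{eq:index}, Lemma \ref{lem:kernel}(1) and Theorem \ref{thm:tor}, property (1) holds as soon as $t(\Theta|_{S^{\cl}})\leq c\mu\log\mu$. Also, $\rank\ker\Psi_\ep$ equals the rank of the kernel of $\Theta$ on $S^{\cl}$.

\smallskip
\noindent\textbf{Case 1: some prime $\ell$ divides $N$ exactly once.}
Then $\ell\nmid M$. Put
\[
\Theta=\ell U_\ell^2-[\ell]\langle\ell\rangle ,
\]
where $\langle\ell\rangle$ is the diamond operator modulo $M$. For $f\in\cE_\kappa$ we have $\ell a_\ell(f)^2=\kappa(\ell)\chi_f(\ell)$, with $\chi_f$ viewed modulo $M$ \cite[Thm.~4.6.17]{Mi}. So $\Theta f^\circ=0$, and Proposition \ref{prop:BE} gives $\rank\ker\Psi_\kappa\geq\#\cE_\kappa$.

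By Lemma \ref{lem:wt1}(3), the eigenvalues of $U_\ell$ on $S^{\cl}$ are Frobenius eigenvalues of Artin representations. Each eigenvalue of $\Theta$ on $S^{\cl}$ is therefore a unit times $\ell-\xi$, for some root of unity $\xi$. We have
\[
v(\ell-\xi)\leq v(\ell^{p-1}-1)\leq c\log N.
\]
Indeed, the first inequality is clear if $\xi^{p-1}=1$, and otherwise $v(\ell-\xi)<1$. Hence $\Theta$ is injective on $S^{\cl}$, and its determinant has valuation at most $c\mu\log\mu$. This proves (1) and (2).

\smallskip
\noindent\textbf{Case 2: $\ell^2\mid N$ for every prime $\ell\mid N$.}
Since $64\mid N$, the operator $R_\chi$ acts on $\cS$ for every quadratic character $\chi$ unramified at the primes not dividing $N$. Choose such a character $\chi_0$ that is ramified at all primes dividing $N$. Then $\pi_0=R_{\chi_0}^2$ is the idempotent that deletes the coefficients $a_n$ with $(n,N)>1$.

Write $\cS=\bigoplus_\m\cS_\m$, where $\m$ runs over the maximal ideals of the $\Lambda$-algebra generated by the diamond operators and the $T_\ell$ with $\ell\nmid Np$. Let $\bar\rho_\m$ be the associated semisimple residual representation. Call $\m$ \emph{real} if $\bar\rho_\m\otimes\chi\simeq\bar\rho_\m$ for a non-trivial even quadratic character $\chi$ that is unramified at the primes not dividing $N$.

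Such a character $\chi=\chi_\m$ is unique. If there were two, say $\chi$ and $\chi'$, then $\mathrm{End}(\bar\rho_\m)$ would be $1\oplus\chi\oplus\chi'\oplus\chi\chi'$. Complex conjugation would act trivially on it, whereas $\bar\rho_\m$ is odd and $p>2$.

If $\m$ is real, then $R_{\chi_\m}$ preserves $\cS_\m$. Define an idempotent $\pi$ of $\cS$ by
\[
\pi|_{\cS_\m}=
\begin{cases}
\frac12(1-R_{\chi_\m})\,\pi_0&\text{if $\m$ is real},\\
\pi_0&\text{otherwise}.
\end{cases}
\]
Put $\Theta=1-\pi$. It acts on $S^{\cl}$ as an idempotent, so $t(\Theta|_{S^{\cl}})=0$. This proves (1).

For (2), attach a mass $m(f)$ to each newform $f$ occurring in $S(\kappa)$ or $S^{\cl}$, as follows. Let $\m$ be the maximal ideal of $f$. Put $m(f)=1$ if $\m$ is not real. If $\m$ is real, put $m(f)=0$ when $f\otimes\chi_\m=f$, and $m(f)=1/2$ otherwise.

The series $\pi_0f^\circ$ for distinct $f$ are linearly independent, and $R_\chi\pi_0f^\circ=\pi_0(f\otimes\chi)^\circ$. So if a set of newforms is stable under $f\mapsto f\otimes\chi_\m$, the corresponding series $\pi f^\circ$ span a space of dimension $\sum m(f)$.

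Apply this to the split newforms occurring in $S(\kappa)$. The series $\pi f^\circ$ is obtained from $f^\circ$ by deleting certain coefficients. Deleting the same coefficients from the companion $g$ of Proposition \ref{prop:BE} gives $g'\in S(\kappa^{-1})$ with $\Psi_\kappa(\pi f^\circ,g')=0$. A newform of weight at least $2$ has no non-trivial even self-twist \cite[\S4]{Ri}, so each mass is at least $1/2$. Therefore
\begin{equation}\label{eq:lower}
\rank\ker\Psi_\kappa\ \geq\ \tfrac12\,\#\cE_\kappa+\sum_{f\text{ with CM in }S(\kappa)}m(f).
\end{equation}

In weight one, $\pi_0$ kills $h(q^d)$ for $d>1$. Newforms induced from real quadratic fields have mass $0$. So Lemma \ref{lem:wt1} gives
\begin{equation}\label{eq:upper}
\rank\ker\Psi_\ep=\rank\pi S^{\cl}=\sum_h m(h),
\end{equation}
where $h$ runs over the newforms in $S^{\cl}$ that are induced from an imaginary quadratic field in which $p$ splits. It remains to inject these forms into the CM forms in $S(\kappa)$, preserving masses.

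Let $K$ be such a field, and write $p=\mathfrak p\mathfrak p^*$ in $K$. Consider the $\Z_p$-extension of $K$ unramified outside $\mathfrak p$. Its inertia group at $\mathfrak p$ is open, and the cyclotomic character identifies this group with $1+p\Z_p$. Since $\kappa$ and $\ep$ lie on the same component, $\kappa\ep^{-1}$ factors through $1+p\Z_p$. Fix an extension $\xi_K$ of $\kappa\ep^{-1}$ to the whole Galois group. This character is residually trivial.

For each $h$, write $\rho_h=\Ind_K^\Q\eta$, with $\eta$ unramified at $\mathfrak p^*$. Then $\eta\xi_K$ corresponds to an algebraic Hecke character of type $(k-1,0)$. So $\Ind_K^\Q(\eta\xi_K)=\rho_f$ for an ordinary CM newform $f$ with $\kappa_f=\kappa$. We have $N_f=N_h$ and $\chi_f=\chi_h$, and the residual representations agree. Hence $m(f)=m(h)$.

The form $f$ determines $K$. It also determines $\eta\xi_K$, as the constituent of $\rho_f|_{G_K}$ that is unramified at $\mathfrak p^*$. So $h\mapsto f$ is injective. Now (2) follows from \eqref{eq:lower} and \eqref{eq:upper}.
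\end{proof}

\subsection{Zeros of a minor}

\begin{thm}\label{thm:tech}
The set $\cE(N,M)$ is finite, and
\[
\sum_{f\in\cE(N,M)}p^{-r(f)}\leq c\mu\log\mu .
\]
\end{thm}

\begin{proof}
It suffices to treat one component of $\Lambda$. Write $\Psi$ as a matrix over $\cO[\![\gamma-1]\!]$, and let $\varrho$ be the rank of $\Psi_\ep$. Choose a $\varrho\times\varrho$ minor $\mathcal D$ of $\Psi$ with $v(\mathcal D(\ep))=t(\Psi_\ep)$. In particular, $\mathcal D\neq0$.

By Proposition \ref{prop:Psi}(2), $\Psi_\kappa$ has rank at most $\varrho-\frac12\#\cE_\kappa$. So $\mathcal D$ vanishes at $\kappa$ to some order $n_\kappa\geq\frac12\#\cE_\kappa$. By Weierstrass preparation, only finitely many $n_\kappa$ are non-zero, which proves finiteness. Moreover, $\mathcal D$ is the product of $\prod_\kappa(\gamma-\kappa(\gamma))^{n_\kappa}$ and a power series with integral coefficients. Evaluating at $\ep$ and using Proposition \ref{prop:Psi}(1), we get
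\[
\frac12\sum_\kappa\#\cE_\kappa\cdot v\bigl(\ep(\gamma)-\kappa(\gamma)\bigr)\ \leq\ t(\Psi_\ep)\ \leq\ c\mu\log\mu .
\]
Finally, $v(\ep(\gamma)-1)\geq p^{-2}$ and $v(\kappa_f(\gamma)-1)\geq p^{-r(f)}$. Hence $v(\ep(\gamma)-\kappa_f(\gamma))\geq p^{-r(f)-2}$, and the theorem follows.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:final}

From now on, $N$ is any positive integer prime to $p$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The forms in question lie in $\cE(\mathrm{lcm}(N,64),8)$, and the corresponding index $\mu$ is $O(\psi(N))$. Apply Theorem \ref{thm:tech}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
Put $M=\mathrm{lcm}(N,8)$. Let $f$ be exceptional with $N_f=N$, and let $\eta$ be a character modulo $N$. The newform $f\otimes\eta$ lies in $\cE(M^2,M)$ by \cite[Prop.~3.64]{Sh}, and $r(f\otimes\eta)=r(f)$.

We claim that the fibers of $(f,\eta)\mapsto f\otimes\eta$ have at most $2^{\nu(N)}s(N)$ elements. It suffices to fix $f$ and count the $\eta$ with $N_{f\otimes\eta}=N$. Let $\ell^n$ divide $N$ exactly. Let $\pi_\ell$ be the local component of $f$, and write $a(\cdot)$ for conductor exponents.
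\begin{itemize}
\item If $\pi_\ell$ is a principal series with characters $\chi_1,\chi_2$, then $a(\chi_i\eta_\ell)\leq n/2$ for some $i$.
\item If $\pi_\ell$ is the twist of the Steinberg representation by $\chi_1$, then $a(\chi_1\eta_\ell)\leq n/2$.
\item If $\pi_\ell$ is supercuspidal, then $a(\eta_\ell)\leq n/2$. Otherwise the twist would have conductor exponent $2a(\eta_\ell)>n$.
\end{itemize}
In each case there are at most $2\ell^{\lfloor n/2\rfloor}$ possibilities for the restriction of $\eta_\ell$ to $\Z_\ell^\times$. This proves the claim. Therefore
\[
\varphi(N)\sum_{N_f=N}p^{-r(f)}\ \leq\ 2^{\nu(N)}s(N)\sum_{f'\in\cE(M^2,M)}p^{-r(f')}.
\]
The index $\mu$ attached to $(M^2,M)$ is $O(N\psi(N)\varphi(N))$. Apply Theorem \ref{thm:tech}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density} and Corollary \ref{cor:100}]
An exceptional form with trivial character has $r(f)=0$, by Proposition \ref{prop:BE}. Since $\sum_{N\leq T}\psi(N)\ll T^2$, Theorem \ref{thm:main} gives the bound $O(T^2\log T)$.

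In general, a form of level at most $T$ satisfies $1\leq p^{-r(f)}T/N_f$. By Theorem \ref{thm:main1}, the number of exceptional ones is
\[
\ll\sum_{N\leq T}\frac TN\,s(N)N^{2+\delta/2}\ \leq\ T^{2+\delta/2}\sum_{d\leq\sqrt T}d\cdot\frac T{d^2}\ \ll\ T^{3+\delta}.
\]
This proves (1).

For (2) we need lower bounds for the number of ordinary newforms. Let $k>2$ satisfy $k\equiv2\pmod{p-1}$. By Hida's control theorem, the ordinary parts of $S_k(\Gamma_0(N),\chi)$ and $S_2(\Gamma_0(Np),\chi)$ have the same dimension for every $N$ prime to $p$ and every $\chi$ modulo $N$. By induction on $N$, the same holds for their $N$-new parts. Every weight two newform of level $Np$ and character $\chi$ is ordinary, since $a_p^2=\chi(p)$.

For squarefree $N$ and $\chi=1$, the number of these weight two newforms is $\varphi(Np)/12+O(2^{\nu(N)})$ \cite[Thm.~1]{Mar}. For $N$ prime and $\chi$ arbitrary, their total number is $(p-1)N^2/24+O(N)$, by the genus formula. Summing over $N\leq T$, we find in weight $k$ at least $cT^2$ ordinary newforms with trivial character, and at least $cT^3/\log T$ in all. There are $\gg W$ such weights $k\leq W$. Together with (1), this proves (2).

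The corollary is the case $W=T$.
\end{proof}

\begin{thebibliography}{CWE2}

\bibitem[BPR]{BPR} M.~Baker, S.~Payne and J.~Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. \textbf{605} (2013), 93--121.

\bibitem[Bos]{Bos} S.~Bosch, \emph{Eine bemerkenswerte Eigenschaft der formellen Fasern affinoider R\"aume}, Math. Ann. \textbf{229} (1977), 25--45.

\bibitem[BE]{BE} C.~Breuil and M.~Emerton, \emph{Repr\'esentations $p$-adiques ordinaires de $\mathrm{GL}_2(\Q_p)$ et compatibilit\'e local-global}, Ast\'erisque \textbf{331} (2010), 255--315.

\bibitem[Buz]{Buz} K.~Buzzard, \emph{Analytic continuation of overconvergent eigenforms}, J. Amer. Math. Soc. \textbf{16} (2003), 29--55.

\bibitem[BT]{BT} K.~Buzzard and R.~Taylor, \emph{Companion forms and weight one forms}, Ann. of Math. \textbf{149} (1999), 905--919.

\bibitem[CaGe]{CaGe} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. \textbf{211} (2018), 297--433.

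\bibitem[CWE1]{CWE1} F.~Castella and C.~Wang-Erickson, \emph{Class groups and local indecomposability for non-CM forms}, with an appendix by H.~Hida, J. Eur. Math. Soc. \textbf{24} (2022); arXiv:1807.02499.

\bibitem[CWE2]{CWE2} F.~Castella and C.~Wang-Erickson, \emph{Critical $\Lambda$-adic modular forms and bi-ordinary complexes}, arXiv:2406.08460.

\bibitem[Col]{Col} R.~Coleman, \emph{Classical and overconvergent modular forms}, Invent. Math. \textbf{124} (1996), 215--241.

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES \textbf{82} (1995), 5--96.

\bibitem[DS]{DS} P.~Deligne and J.-P.~Serre, \emph{Formes modulaires de poids $1$}, Ann. Sci. \'Ec. Norm. Sup. \textbf{7} (1974), 507--530.

\bibitem[Em]{Em} M.~Emerton, \emph{A $p$-adic variational Hodge conjecture and modular forms with complex multiplication}, preprint.

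\bibitem[Gh]{Gh} E.~Ghate, \emph{On the local behavior of ordinary modular Galois representations}, Progr. Math. \textbf{224} (2004), 105--124.

\bibitem[GV]{GV} E.~Ghate and V.~Vatsal, \emph{On the local behaviour of ordinary $\Lambda$-adic representations}, Ann. Inst. Fourier \textbf{54} (2004), 2143--2162.

\bibitem[Hi86]{Hi86} H.~Hida, \emph{Iwasawa modules attached to congruences of cusp forms}, Ann. Sci. \'Ec. Norm. Sup. \textbf{19} (1986), 231--273.

\bibitem[Hi02]{Hi02} H.~Hida, \emph{Control theorems of coherent sheaves on Shimura varieties of PEL type}, J. Inst. Math. Jussieu \textbf{1} (2002), 1--76.

\bibitem[Hi13]{Hi13} H.~Hida, \emph{Local indecomposability of Tate modules of non-CM abelian varieties with real multiplication}, J. Amer. Math. Soc. \textbf{26} (2013), 853--877.

\bibitem[Ka]{Ka} N.~Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Lecture Notes in Math. \textbf{350} (1973), 69--190.

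\bibitem[KM]{KM} N.~Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton Univ. Press, 1985.

\bibitem[Mak]{Mak} A.~Maksoud, \emph{On Hecke algebras at exceptional Eisenstein primes}, arXiv:2610.35559.

\bibitem[Mar]{Mar} G.~Martin, \emph{Dimensions of the spaces of cusp forms and newforms on $\Gamma_0(N)$ and $\Gamma_1(N)$}, J. Number Theory \textbf{112} (2005), 298--331.

\bibitem[Mi]{Mi} T.~Miyake, \emph{Modular forms}, Springer, 1989.

\bibitem[Pi]{Pi} V.~Pilloni, \emph{Overconvergent modular forms}, Ann. Inst. Fourier \textbf{63} (2013), 219--239.

\bibitem[Ri]{Ri} K.~Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. \textbf{601} (1977), 17--51.

\bibitem[Sch]{Sch} G.~Schaeffer, \emph{Hecke stability and weight $1$ modular forms}, Math. Z. \textbf{281} (2015), 159--191.

\bibitem[Se]{Se} J.-P.~Serre, \emph{Abelian $l$-adic representations and elliptic curves}, Benjamin, 1968.

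\bibitem[Sh]{Sh} G.~Shimura, \emph{Introduction to the arithmetic theory of automorphic functions}, Princeton Univ. Press, 1971.

\bibitem[Zh]{Zh} B.~Zhao, \emph{Local indecomposability of Hilbert modular Galois representations}, Ann. Inst. Fourier \textbf{64} (2014), 1521--1560.

\end{thebibliography}
\end{document}
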